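\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[totalheight=24 true cm, totalwidth=15 true cm]{geometry}

\title{A Skolem-Mahler-Lech theorem with polylogarithmic exceptions and Picard-Vessiot theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{definition}
\newtheorem{ex}[theo]{Example}

\newcommand{\Gl}{\operatorname{GL}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\seq}{\operatorname{Seq}}
\newcommand{\s}{\sigma}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
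\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}

\begin{document}
\maketitle

\begin{abstract}
We consider an arbitrary linear difference equation with rational function coefficients in characteristic zero. We prove that, apart from finitely many arithmetic progressions, a solution has $O((\log N)^\kappa)$ zeros in any interval of length $N$, where $\kappa$ depends only on the order. The best general bound known before was $o(N)$.

As a consequence, a Picard-Vessiot extension always exists inside the ring of sequences modulo such sparse sets, and the associated case of the dynamical Mordell-Lang conjecture holds up to such a set.
\end{abstract}

\section{Introduction}

Fix a field $\Bbbk$ of characteristic zero, write $\s$ for the shift $z\mapsto z+1$, and let
\[E=\s^d(y)+h_{d-1}\s^{d-1}(y)+\cdots+h_0y,\qquad h_0,\ldots,h_{d-1}\in\Bbbk(z).\]
We assume $h_0\neq0$, since otherwise the order can be lowered. Two questions about $E$ motivate this paper.

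\bigskip
\noindent{\bf Problem SML:} Do the zeros of a solution $f\colon\N\to\Bbbk$ of $E$ always consist of finitely many arithmetic progressions and a finite set?

\bigskip
\noindent{\bf Problem PV:} Can a Picard-Vessiot extension for $E$ always be realized in the ring of sequences?

\bigskip
The first question is due to Rubel \cite[Problem 16]{Ru}. Wibmer \cite{Wi} proved that the two problems are equivalent to each other and to a case of the dynamical Mordell-Lang conjecture. Positive answers are known under extra hypotheses, for example if the $h_i$ are polynomials and $h_0$ is constant, or has no root modulo infinitely many primes \cite{BBY}; see also \cite{BL,Wi}. The Legendre recurrence was settled recently \cite{KM,De}, and Ghioca and Xie \cite{GX} treated the analogue in which the shift is replaced by a map of degree at least two. For arbitrary $E$, the strongest results we know say that the zeros outside the progressions have density zero (B\'ezivin \cite{Be}, Methfessel \cite{Me}), and even Banach density zero (Bell, Ghioca and Tucker \cite{BGT}).

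Here we show, with no hypothesis on $E$, that the number of these exceptional zeros in any interval of length $N\geq2$ is at most
\[C(\log N)^\kappa,\]
where $C$ depends only on $E$ and $\kappa$ only on $d$ (Theorem \ref{theo:main}). It follows that the three equivalent conditions of \cite[Theorem 3.1]{Wi} hold for every equation once finite exceptional sets are replaced by sets of this size (Theorem \ref{theo:PV}). We do not prove that the exceptional set is finite, so Problem SML itself remains open.

The proof is archimedean. The formal solutions at infinity turn zeros into integer points very close to an analytic hypersurface. We count these points with the determinant method of Bombieri and Pila \cite{BP}, lowering the dimension step by step as in Pila and Wilkie \cite{PW}, with polylogarithmic degrees as in Binyamini and Novikov \cite{BN}. For Legendre polynomials, lattice point counting was used earlier by Mangoubi and Weller Weiser \cite{MW}. Our hypersurface comes from divergent series and is only known approximately, so we do not use the counting theorems of these papers. What takes their place is a lower bound along algebraic curves, obtained from the difference equation itself.

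\section{Formal solutions and preliminaries}\label{sec:prelim}

Until the end of Section \ref{sec:small} the ground field is $\C$. Let $A\in\Gl_d(\C(z))$ be the companion matrix of $E$. Fix $n_0$ such that $A(n)$ is defined and invertible for $n\geq n_0$. A \emph{solution} is a sequence $f$ such that $w(n)=(f(n),\ldots,f(n+d-1))^t$ satisfies $w(n+1)=A(n)w(n)$ for $n\geq n_0$. A sequence that satisfies $E$ only for large $n$ differs from a solution in finitely many terms.

Implied constants, and the meaning of ``large'', may depend on $E$ and $n_0$. We write $|\cdot|$ for the maximum norm, $\Delta=\s-1$ and $\ee(x)=\exp(2\pi\sqrt{-1}\,x)$. The \emph{height} of an integer polynomial is the logarithm of the largest absolute value of a coefficient.

\medskip
The formal classification of difference systems (\cite{Tu,Pr}, \cite[Chapter 6]{vdPS}) provides an integer $s\geq1$ and, with $u=z^{-1/s}$, the following data:
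\begin{itemize}
\item functions $\psi_j=\lambda_jz\log z+q_j(z)$ for $1\le j\le d$, where $\lambda_j\in\frac1s\Z$ and $q_j$ is a polynomial of degree at most $s$ in $z^{1/s}$;
\item a constant triangular matrix $\Gamma$ commuting with $\diag(\psi_j)$;
\item a matrix $T\in\Gl_d(\C((u)))$ with $\s(T)\widetilde A=AT$, where $\widetilde A=(1+1/z)^\Gamma\diag(e^{\Delta\psi_j})$.
\end{itemize}
The entries of $\widetilde A$ are convergent, and $e^{\Delta\psi_j}=\rho_jz^{\lambda_j}(1+O(u))$ with $\rho_j\in\C^\times$.

A \emph{difference module} is a finite dimensional vector space with a bijective $\s$-semilinear map $\tau$. The module of $E$ is the space of rows $\C(z)^d$ with $\tau(v)=\s(v)A$. Over the field of Puiseux series in $1/z$, the composition factors of a difference module have dimension one, with multipliers $\rho z^\lambda(1+o(1))$. Since $\s(g)/g=1+o(1)$ for $g\neq0$, the pairs $(\lambda,\rho)$ are invariants. We call them the \emph{types} of the module. The types of a subquotient are among those of the module, and the types of $E$ are the $(\lambda_j,\rho_j)$.

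\begin{defi}
Put $\Omega(E)=\{\rho_i/\rho_j\mid\lambda_i=\lambda_j\}$. We call $E$ \emph{admissible} if every $\gamma\in\Omega(E)\smallsetminus\{1\}$ with $|\gamma|=1$ is algebraic and not a root of unity.
\end{defi}

Define rows $\ell_0=(1,0,\ldots,0)$ and $\ell_{k+1}=\s(\ell_k)A$, so that $\ell_k=\ell_0A(z+k-1)\cdots A(z)$.

\begin{lemma}\label{lemma:twist}
Let $\zeta_1,\ldots,\zeta_m\in\C^\times$ satisfy $\zeta_i/\zeta_j\notin\Omega(E)$ for $i\neq j$. Then the rows $(\zeta_1^k\ell_k,\ldots,\zeta_m^k\ell_k)$, for any $md$ consecutive values of $k$, are linearly independent over $\C(z)$.
\end{lemma}
\begin{proof}
Let $M_i$ be $\C(z)^d$ with the map $\zeta_i\tau$. Its types are the $(\lambda_j,\zeta_i\rho_j)$, so no two of the $M_i$ have a common composition factor. The submodule of $\bigoplus M_i$ generated by $(\ell_0,\ldots,\ell_0)$ projects onto each $M_i$, hence is the whole sum. So the first $md$ iterates of this vector form a basis, and the same then holds for any $md$ consecutive iterates.
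\end{proof}

Let $\cD_N$ be the disc $|z-N|\leq N/2$. The growth estimate in the next proof is of a well known kind (cf.\ \cite{BD}).

\begin{lemma}\label{lemma:approx}
There is $\delta>0$ such that for every large $N$ there are holomorphic matrices $G$ and $A_N$ on $\cD_N$ with
\[|G|,\ |G^{-1}|\leq N^{O(1)},\qquad |A_N-A|\leq e^{-N^\delta},\]
for which $Y=G\diag(e^{\psi_j})$ satisfies $Y(z+1)=A_N(z)Y(z)$.
\end{lemma}
\begin{proof}
We have $\s(T)=AT\widetilde A^{-1}$. So each entry $\sum t_ku^k$ of $T$ is annihilated by a non-zero operator $\cL=\sum a_i\Delta^i$ whose coefficients are convergent Laurent series in $u$. The coefficient of $u^{k+is}$, the lowest power that can occur in $\Delta^iu^k$, is a polynomial of degree $i$ in $k$. Hence
\[\cL u^k=u^{k+\nu}\Big(\chi(k)+\sum_{j\geq1}c_j(k)u^j\Big)\]
with a fixed integer $\nu$ and a non-zero polynomial $\chi$. Cauchy's estimate on a circle of radius comparable to $1/(|k|+1)$ gives $|c_j(k)|\leq(|k|+2)^{O(j)}$. From $\chi(k)t_k=-\sum_{j\geq1}c_j(k-j)t_{k-j}$ we get by induction $|t_k|\leq(k+2)^{O(k)}$ for $k\geq1$.

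Let $T_N$ be the truncation of $T$ at order $K=\lceil N^\delta\rceil$, with $\delta$ small. For each fixed $K_0$, it differs on $\cD_N$ from the truncation at order $K_0$ by $O(N^{-K_0/2s})$. Therefore $|T_N^{\pm1}|\leq N^{O(1)}$ on $\cD_N$. The matrix $\s(T_N)\widetilde A-AT_N$ vanishes to order at least $K-O(1)$ at $u=0$, and is bounded by $K^{O(K)}$ on a small fixed circle. By the Schwarz lemma it is at most $N^{-K/2s}$ on $\cD_N$. Take $G=T_Nz^\Gamma$ and $A_N=\s(T_N)\widetilde AT_N^{-1}$.
\end{proof}

We write $y_j=G_{1j}e^{\psi_j}$ for the entries of the first row of $Y$. We also split
\[\psi_j=R_j+2\pi\sqrt{-1}\,\varphi_j,\]
with $R_j$ and $\varphi_j$ holomorphic and real on the positive axis. Then $\varphi_j$ is a polynomial of degree at most $s$ in $z^{1/s}$, and on $\cD_N$ we have $\varphi_j'=O(1)$ and $\psi_j'=O(\log N)$. The derivative of $R=R_i-R_j$ is zero, or asymptotic to $a\log z$ or $az^{-b}$ with real $a\neq0$. Thus, for large $N$,
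\begin{equation}\label{eq:R}
R\text{ is monotone on }\cD_N\cap\mathbb{R},\quad\text{and}\quad|R'(z)|\ll|R'(z')|\ \text{ for }z,z'\in\cD_N.
\end{equation}

Besides the theorems of B\'ezout and Schottky, we shall use four published results.
\begin{enumerate}
\item[(F1)] If $\gamma$ is algebraic, $|\gamma|=1$, and $\gamma$ is not a root of unity, then $|\gamma^q-1|\geq q^{-C(\gamma)}$ for $q\geq2$ \cite[Theorem 3.1]{Ba}. So for admissible $E$ we have $|\zeta-\gamma|\geq N^{-O(1)}$ whenever $\gamma\in\Omega(E)$ and $\zeta\neq1$ is a root of unity of order at most $N$.
\item[(F2)] If $P\in\Z[X]$ is non-zero, with degree and height at most $B\geq2$, then $|P(\pi)|\geq\exp(-O(B^3))$ \cite[Theorem 2]{NW}.
\item[(F3)] On an irreducible affine variety of dimension $p$ and degree at most $B$, the polynomials of degree at most $K$ span a space of dimension at most $B\binom{K+p}{p}$ \cite{Ch}.
\item[(F4)] Let $g$ be holomorphic with $|g|\leq e^\Lambda$ on $|t|\leq20\varrho$, and let $\max_{|t|\leq\varrho}|g|\geq e^{-\Lambda}$. Then $|g|\geq e^{-O(\Lambda)}$ on some circle $|t|=\varrho'$ with $\varrho\leq\varrho'\leq2\varrho$. This is the minimum modulus theorem \cite[Chapter I, Theorem 11]{Le}, applied at a point where the maximum is attained.
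\end{enumerate}

\section{Exponential sums and interpolation}

The two lemmas of this section do not involve $E$. The first makes quantitative the linear independence of exponentials of algebraic functions. It is important that the coefficients $b_a$ are arbitrary complex polynomials. We write $\|b\|$ for the largest absolute value of a coefficient of $b$.

\begin{lemma}\label{lemma:exp}
For every $m$ there is $c=c(m)$ with the following property. Let $\cA\subset\Z^m$ be finite, let $w\in\N$, and let $B$ be large in terms of $\cA$ and $w$. Let $\nu=(\nu_1,\ldots,\nu_m)$ be holomorphic on $|t|\leq1$ with $|\operatorname{Im}\nu_i|\leq B$. Assume that $P_i(t,\nu_i)=0$ for non-zero $P_i\in\Z[t,y]$ of degree and height at most $B$. Let $a_0\in\cA$ be such that $(a-a_0)\cdot\nu$ is non-constant for all other $a\in\cA$. Then, for all $b_a\in\C[t]$ of degree at most $w$,
\[\max_{|t|\leq1}\Big|\sum_{a\in\cA}b_a(t)\,\ee(a\cdot\nu(t))\Big|\geq e^{-B^c}\|b_{a_0}\|.\]
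\end{lemma}
\begin{proof}
In this proof constants depend on $\cA$ and $w$. Merging terms does not affect $b_{a_0}$, so we may assume that $(a-a')\cdot\nu$ is non-constant for all $a\neq a'$. By Gelfond's inequality we may take the $P_i$ irreducible, of height $O(B)$. Then $\Theta=\prod_i\partial_yP_i(t,\nu_i)$ is not identically zero.

The functions $t^j\ee(a\cdot\nu)$ with $j\leq w$ and $a\in\cA$ are linearly independent. Indeed, differentiating a shortest relation between the $\ee(a\cdot\nu)$ with algebraic function coefficients would show that some $\ee((a-a')\cdot\nu)$ is algebraic, which is impossible at a pole of $(a-a')\cdot\nu$. So the Wronskian $W$ of these functions is non-zero. Implicit differentiation gives
\[W=\ee\Big((w+1)\sum_a a\cdot\nu\Big)\,\Theta^{-C}\,Q(t,\nu,2\pi\sqrt{-1}),\]
where $C=O(1)$ and $Q\in\Z[t,y_1,\ldots,y_m,X]$ has degree and height $O(B)$.

Choose a coefficient $Q_0$ of $Q$, as a polynomial in $X$, with $Q_0(t,\nu(t))\not\equiv0$. The points $(t,\nu(t))$ lie on an irreducible curve of degree at most $B^m$, so $\Theta Q_0$ has $O(B^{m+1})$ zeros on it. Hence $\Theta Q_0$ is non-zero at a rational $t_0\in[0,\frac12]$ with denominator $O(B^{m+1})$. The numbers $\nu_i(t_0)$ generate a field of degree at most $B^m$ and have logarithmic Weil height $O(B^2)$.

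Multiply the non-zero polynomial $Q(t_0,\nu(t_0),2\sqrt{-1}X)$ by its conjugates and by a denominator. The result is an integer polynomial of degree and height $O(B^{m+4})$. The extra factors at $X=\pi$, and also $\Theta(t_0)$, are at most $\exp(O(B^{m+4}))$. So (F2) gives $|W(t_0)|\geq\exp(-O(B^{3m+12}))$.

By Cauchy's estimates the entries of the Wronskian matrix at $t_0$ are at most $e^{O(B)}$, and the relevant derivatives of our sum at $t_0$ are bounded by a constant times its maximum. Cramer's rule now gives the claim with $c=3m+13$.
\end{proof}

The second lemma says that near the zeros of a function $F$ most holomorphic functions are small, provided $F$ is not too small on a surrounding set. Let $\cH$ be the Hardy space of the unit polydisc in $\C^r$, with norm the $\ell^2$-norm of the Taylor coefficients. The \emph{hull} of a compact set $\Sigma$ consists of the $\xi$ with $|P(\xi)|\leq\max_\Sigma|P|$ for all polynomials $P$.

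\begin{lemma}\label{lemma:interp}
Let $F$ be holomorphic with $|F|\leq1$ on the unit polydisc. Let $\Sigma\neq\emptyset$ be a compact subset of the closed polydisc of radius $\frac14$ on which $|F|\geq e^{-\Lambda}$. Let $q$ be the dimension of the space of functions on $\Sigma$ given by polynomials of degree less than $K$, where $K\geq1$. Then there is a subspace $\cH_0\subset\cH$ of codimension at most $3q\Lambda/K$ such that
\[|g(\xi)|\ll_r2^{K/2}\big(q2^{-K}+|F(\xi)|\big)\|g\|\]
for all $g\in\cH_0$ and all $\xi$ in the hull of $\Sigma$.
\end{lemma}
\begin{proof}
Choose $\xi_1,\ldots,\xi_q\in\Sigma$ maximizing the absolute value of the evaluation determinant of a basis of that space. The associated Lagrange polynomials are bounded by $1$ on $\Sigma$. So $|P(\xi)|\leq q\max_i|P(\xi_i)|$ if $\deg P<K$ and $\xi$ is in the hull. On the polydisc of radius $\frac14$, any $h\in\cH$ differs from its Taylor polynomial of degree less than $K$ by $O_r(2^{-K}\|h\|)$. Hence, if $\mathcal I\subset\cH$ is the subspace of functions vanishing at all $\xi_i$, then
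\[|h(\xi)|\ll_rq2^{-K}\|h\|\qquad\text{for }h\in\mathcal I.\]

Multiplication by $F$ is a contraction of the $q$-dimensional Hilbert space $\cH/\mathcal I$. Its determinant is $\prod F(\xi_i)$, of absolute value at least $e^{-q\Lambda}$. So at most $3q\Lambda/K$ of its singular values are below $2^{-K/2}$. Let $\cH_0$ be the preimage of the span of the left singular vectors belonging to the other singular values. Every $g\in\cH_0$ can be written as $Fg_1+h$ with $\|g_1\|\leq2^{K/2}\|g\|$ and $h\in\mathcal I$. Then $\|h\|\leq2^{K/2+1}\|g\|$, and the estimate follows.
\end{proof}

\section{Small values of solutions}\label{sec:small}

Throughout this section $E$ is admissible. The exponents $\kappa$ depend only on $d$. Each statement remains true if $\kappa$ is increased. The following proposition is the core of the paper.

\begin{prop}\label{prop:core}
There is $\kappa$ such that for large $N$, every non-empty $J\subset\{1,\ldots,d\}$ and all $c_j\in\C^\times$, at most $(\log N)^\kappa$ integers $n\in[N,1.01N]$ satisfy
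\begin{equation}\label{eq:small}
\Big|\sum_{j\in J}c_jy_j(n)\Big|\leq e^{-(\log N)^\kappa}\max_{j\in J}|c_je^{\psi_j(n)}|.
\end{equation}
\end{prop}
\begin{proof}
We construct exponents $\kappa_r$, valid for $|J|\leq r$, by induction from $\kappa_0=2$. Number the indices so that $J=\{1,\ldots,r\}$. Put $L=(\log N)^{\kappa_{r-1}}$ and $L'=(\log N)^{\kappa_r}$, where $\kappa_r>\kappa_{r-1}$ will be chosen in Step 2.

\medskip\noindent\emph{Step 1: Integer points near a hypersurface.}
Discard the at most $2^dL$ integers that satisfy \eqref{eq:small} with $\kappa_{r-1}$ for a non-empty proper subset of $J$. Let $S$ be the set of remaining solutions of \eqref{eq:small} with $\kappa_r$. For $n\in S$, each $|c_je^{\psi_j(n)}|$ is at least $e^{-2L}$ times the largest of them. Otherwise we could omit the index $j$, and $n$ would have been discarded.

We may assume that $H=\max S-\min S$ is at least $20d^2$. On $\C^r$ take coordinates $(z,m_2,\ldots,m_r)$, put $m_1=0$, and let
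\[x_j=\varphi_j(z)-\varphi_1(z)-m_j.\]
Identify $n\in S$ with the point of $\Z^r$ at which $z=n$ and all $x_j\in[0,1)$. Its coordinates are $O(N)$. Define
\[F=\sum_{j\in J}\frac{c_jy_j(z)\,\ee(-m_j)}{c_1e^{\psi_1(z)}}=\sum_{j\in J}\frac{c_j}{c_1}\,e^{R_j(z)-R_1(z)}\,G_{1j}(z)\,\ee(x_j).\]
Let $\Pi_a$ be the polydisc $|z-\min S|\leq2aH$, $|x_j|\leq aC_0$, where $C_0\geq2$ is an absolute constant fixed in Step 4. On $\Pi_4$ we have $z\in\cD_N$. Comparing the values at $\min S$ and $\max S$ and using \eqref{eq:R}, we get $H|R_j'-R_1'|\ll L$ on $\cD_N$. Hence
\begin{equation}\label{eq:moderate}
\log\big|(c_j/c_1)e^{R_j-R_1}\big|=O(L)\quad\text{and}\quad|F|\leq e^{O(L)}\quad\text{on }\Pi_4.
\end{equation}
At the points of $S$ we have $|F|\leq e^{2L-L'}$, whereas every non-empty proper subsum of $F$ has absolute value at least $e^{-3L}$.

\medskip\noindent\emph{Step 2: Lowering the dimension.}
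We shall find $c=c(d)\geq1$ for which the following holds.

\smallskip
\noindent{\bf Claim.} \emph{Let $V\subset\C^r$ be irreducible of dimension $p\geq1$ and degree at most $B$, where $L\leq B$ and $B^c\leq L'$. Then some polynomial of degree at most $B^c$ vanishes on $S\cap V$ but not on $V$.}

\smallskip
Starting from $\C^r$, apply the claim and B\'ezout's theorem $r$ times to all components of positive dimension. This gives $|S|\leq L^{(c+1)^r}$. So $\kappa_r=((c+1)^r+1)\kappa_{r-1}$ completes the induction.

To prove the claim, write $B^*$ for any power of $B$ whose exponent depends only on $d$ and not on $c$. We take $c$ larger than all these exponents. Since $B\geq(\log N)^2$, constants depending on $E$ are absorbed in $B^*$. Since $B\leq L'$, the quantity $e^{-N^\delta/2}$ is negligible compared with $e^{-B^*}$.

Suppose the claim fails for $V$. Then $S\cap V$ has at least two points, so $z$ is non-constant on $V$. Choose a transcendence basis $t_1=z,t_2,\ldots,t_p$ of $\C(V)$ among the coordinates. Each other coordinate $m_j$ satisfies on $V$ an irreducible equation $P_j(t_1,\ldots,t_p,m_j)=0$ of degree at most $B$. As the claim fails, $P_j$ spans the space of polynomials in these variables, of degree at most $\deg P_j$, that vanish on $S\cap V$. By Cramer's rule we may take $P_j$ with integer coefficients and height at most $B^*$. Near a point of $V$ where no $\partial P_j/\partial m_j$ vanishes, the equations $P_j=0$ define a manifold of dimension $p$, which therefore coincides with $V$.

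In Steps 3 and 4 we construct a polynomial $Q$ of degree at most $B^*$, not vanishing on $V$, with the following property.
\begin{itemize}
\item[($\ast$)] Every point of $S'=(S\cap V)\smallsetminus\{Q=0\}$ is the centre of an analytic disc in $V\cap\Pi_1$ on whose boundary $|F|\geq e^{-B^*}$.
\end{itemize}

\noindent\emph{Step 3: The case $p\geq2$.}
Let $Q=\prod_j\partial P_j/\partial m_j$ and $\xi\in S'$. The factors of $Q$ are non-zero integers at $\xi$. Put $t_2=t_2(\xi)+t/q_0$ and keep the other $t_i$ fixed, including $z$. For a suitable integer $q_0$ with $20\le q_0\leq e^{B^*}$, Rouch\'e's theorem solves the equations $P_j=0$ holomorphically on $|t|\leq20$. We obtain a disc $m_j=m_j(\xi)+\nu_j(t)$ in $V\cap\Pi_1$, with $\nu_j(0)=0$ and $|\nu_j|\leq1$. Each $\nu_j$ satisfies an integer equation of degree and height at most $B^*$.

On this disc $F=\sum_jF_j(\xi)\,\ee(-\nu_j(t))$, where $F_j$ is the $j$-th summand of $F$. The indices with $\nu_j\equiv0$ include $1$ and exclude the index of $t_2$. So they contribute a non-empty proper subsum, of absolute value at least $e^{-3L}$. The other $\nu_j$ are non-constant. Lemma \ref{lemma:exp} gives $\max_{|t|\leq1}|F|\geq e^{-B^*}$, and (F4) gives ($\ast$).

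\medskip\noindent\emph{Step 4: The case $p=1$.}
The expression $P_j(z,\varphi_j-\varphi_1-a)$ is a polynomial of degree $O(B)$ in $z^{1/s}$. It vanishes identically for at most one constant $a$, because conjugates over $\C(z)$ have the same trace. For each $j\ge2$ choose two values $a\in\{2,3,4\}$ for which it does not. Call a point \emph{bad} if it is a zero of one of these expressions, or of the leading coefficient or discriminant of some $P_j$ with respect to $m_j$. Let $Q=\prod(z-n)$, taken over the $O(B^2)$ integers $n$ within distance $41d^2$ of a bad point.

Consider a point of $S'$ with $z=n$. Over $|z-n|\leq40d^2$, the branch of $V$ through it is a holomorphic graph $m_j=\mu_j(z)$, with $\mu_1=0$. On this graph $x_j$ omits the two chosen values, and $x_j(n)\in[0,1)$. By Schottky's theorem $|x_j|\leq C_0$ for $|z-n|\leq20d^2$, with an absolute constant $C_0$. So this part of the graph lies in $\Pi_1$, and $\operatorname{Im}\mu_j=O(1)$ on it. Regard $F$ as a function of $z$ on the graph. By (F4) it suffices to prove
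\begin{equation}\label{eq:goal}
\max_{|z-n|\leq d^2}|F|\geq e^{-B^*}.
\end{equation}

\emph{Elimination of the solutions.} Let $Y_j$ be the $j$-th column of $Y$, and put $U_j=c_j\ee(-\mu_j)Y_j/(c_1e^{\psi_1})$. For $|z-n|\leq1$ and $0\leq k<d^2$, Lemma \ref{lemma:approx} gives
\begin{equation}\label{eq:shift}
e^{\psi_1(z+k)-\psi_1(z)}F(z+k)=\sum_{j\in J}\ee\big(\mu_j(z)-\mu_j(z+k)\big)\,\ell_k(z)\,U_j(z)+O(e^{-N^\delta/2}).
\end{equation}
If $\Delta\mu_i-\Delta\mu_j$ is a constant integer, then $U_i$ and $U_j$ have the same coefficient in \eqref{eq:shift}. Merge such terms, and let $J_0$ be a set of representatives. A merged vector is $G$ times a vector with an entry of absolute value at least $e^{-O(L)}$, by \eqref{eq:moderate}. So its norm is at least $e^{-O(L)}$.

Let $\cM(z)$ be the square matrix with rows
\[\Big(\ee\big(\mu_j(z)-\mu_j(z+k)\big)\ell_k(z)\Big)_{j\in J_0},\qquad0\leq k<d|J_0|.\]
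Its entries are at most $N^{O(1)}$. Multiplying \eqref{eq:shift} by the adjugate of $\cM$ shows that \eqref{eq:goal} follows from
\begin{equation}\label{eq:det}
\max_{|z-n|\leq1}|\det\cM(z)|\geq e^{-B^*}.
\end{equation}

\emph{Expansion of the determinant.} Divide $J_0$ into classes $\cC$, putting $i$ and $j$ together if $\Delta\mu_i-\Delta\mu_j$ is a constant $\beta$. In that case $\mu_i-\mu_j-\beta z$ is algebraic and periodic, hence constant. So $m_i-m_j-\beta z$ is constant on $V$. As $S\cap V$ has two points, $\beta$ is rational with denominator at most $N$. Also $\beta\notin\Z$ if $i\neq j$.

For each class let $\mu_\cC$ be one of its functions $\mu_j$, and put $\zeta_j=\ee(\Delta\mu_\cC-\Delta\mu_j)$ for $j\in\cC$. For $i\neq j$ in one class, $\zeta_i/\zeta_j\neq1$ is a root of unity of order at most $N$. The Laplace expansion of $\det\cM$ is $\ee(\sum_\cC d|\cC|\mu_\cC(z))$, whose absolute value is $e^{O(1)}$, times
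\begin{equation}\label{eq:laplace}
\sum_Ib_I(z)\,\ee\Big(-\sum_\cC\sum_{k\in I_\cC}\mu_\cC(z+k)\Big),\qquad b_I=\pm\prod_\cC\det\big(\zeta_j^k\ell_k\big)_{k\in I_\cC,\,j\in\cC}.
\end{equation}
Here $I=(I_\cC)$ runs over the partitions of the row indices with $|I_\cC|=d|\cC|$.

\emph{A term that cannot cancel.} Continue the $\mu_\cC$ to the right along a horizontal half-line that starts near $n$ and avoids their singularities. For $\cC\neq\cC'$ the algebraic function $(\Delta\mu_{\cC'}-\Delta\mu_\cC)'$ is non-zero, so on this line it is asymptotic to $az^b$ with $a\neq0$ and $b\in\Q$. Choose $\omega\in\C$ with $\operatorname{Re}(\omega a)\neq0$ for all pairs of classes. Take $z_1$ far out on the line and put $\alpha_\cC(k)=\operatorname{Re}(\omega\mu_\cC'(z_1+k))$. Then the classes can be ordered so that $\alpha_{\cC'}(k)-\alpha_\cC(k)$ is strictly increasing in $k$ whenever $\cC<\cC'$.

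If $\cC<\cC'$ and some element of $I_\cC$ exceeds some element of $I_{\cC'}$, exchanging the two increases $\sum_\cC\sum_{k\in I_\cC}\alpha_\cC(k)$. So this sum has a unique maximum, at the partition $I^\circ$ into consecutive blocks in the order of the classes. It follows that the exponent belonging to $I^\circ$ in \eqref{eq:laplace} differs from every other exponent by a non-constant function.

Multiply \eqref{eq:laplace} by a fixed polynomial in $z$ that clears all denominators. The $b_I$ become polynomials of degree $O(1)$ in $z$. Their coefficients are polynomials in the $\zeta_j$, taken from a finite list that depends only on $E$. Regard the $\zeta_j$ for a moment as variables. By Lemma \ref{lemma:twist}, the coefficients of $b_{I^\circ}$ can vanish simultaneously only where
\[\Xi=\prod_j\zeta_j\cdot\prod_\cC\ \prod_{i\neq j\in\cC}\ \prod_{\gamma\in\Omega(E)}(\zeta_i-\gamma\zeta_j)\]
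vanishes. By the Nullstellensatz they generate an ideal containing a power of $\Xi$. At our values $|\zeta_j|=1$, and $|\Xi|\geq N^{-O(1)}$ by (F1). Hence $\|b_{I^\circ}\|\geq N^{-O(1)}$, and this remains true after the substitution $z=n+t$.

Now apply Lemma \ref{lemma:exp} to the at most $d^3$ functions $\mu_\cC(n+t+k)$. They satisfy integer equations of degree and height at most $B^*$. This proves \eqref{eq:det}, and hence ($\ast$).

\medskip\noindent\emph{Step 5: The interpolation determinant.}
If $S'$ is empty, then $Q$ already satisfies the claim. Otherwise let $\Sigma$ be the union of the boundaries in ($\ast$). Its hull, in the coordinates $(z,x_j)$, contains $S'$. Rescale $\Pi_4$ to the unit polydisc and divide $F$ by $e^{O(L)}$. Then Lemma \ref{lemma:interp} applies with some $\Lambda=B^*$. Put
\[D=\lceil\Lambda B^{p+1}\rceil,\qquad K=\lceil DB\rceil.\]
A polynomial of degree less than $K$ in $z$ and the $x_j$ is a combination of $1,z^{1/s},\ldots,z^{(s-1)/s}$ whose coefficients are polynomials of degree at most $K$ in $z$ and the $m_j$. So $q\ll BK^p$ by (F3). The codimension of $\cH_0$ is therefore $O(\Lambda B^pD^{p-1})$, which is at most $D^p/2$. Moreover $|F|\leq2^{-K}$ on $S'$, because $L'\geq B^c$.

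Consider the $D^p$ monomials in $t_1,\ldots,t_p$ of degree less than $D$ in each variable. They are bounded by $N^{O(D)}$ on $\Pi_4$. Suppose they are linearly independent on $S'$. Then their values at suitable $D^p$ points of $S'$ form an integer matrix with non-zero determinant. All its singular values are at most $N^{O(D)}$. By Lemma \ref{lemma:interp}, at least half of them are at most $N^{O(D)}2^{-K/2}$. Thus $1\leq N^{O(D)}2^{-K/4}$, which is false because $K\geq D(\log N)^2$.

So a non-zero polynomial $P(t_1,\ldots,t_p)$ of degree at most $pD$ vanishes on $S'$. The product $PQ$ has degree at most $B^*$ and vanishes on $S\cap V$ but not on $V$. This contradiction proves the claim.
\end{proof}

Next we pass to sequences that satisfy the equation approximately. The argument is a finite version of Levinson's perturbation theorem (cf.\ \cite{BeLu}).

\begin{prop}\label{prop:approx}
There is $\kappa$ with the following property. Let $N$ be large, $\eta=e^{-(\log N)^\kappa}$, and let $I\subset[N,1.01N]$ be an interval of integers. Let $w\colon I\to\C^d\smallsetminus\{0\}$ satisfy $|w(n+1)-A(n)w(n)|\leq\eta|w(n)|$ whenever $n,n+1\in I$. Then $|\ell_0w(n)|\leq\eta|w(n)|$ for at most $(\log N)^\kappa$ values of $n\in I$.
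\end{prop}
\begin{proof}
Let $\kappa$ exceed the exponent of Proposition \ref{prop:core} by one. Write $w(n)=Y(n)c(n)$, and put
\[\Phi(n)=\max_i|c_i(n)|e^{R_i(n)},\qquad\Phi_j(n)=\Phi(n)e^{-R_j(n)}.\]
Then $|w(n)|$ and $\Phi(n)$ agree up to a factor $N^{O(1)}$. Since $Y(n+1)\Delta c(n)=w(n+1)-A_N(n)w(n)$, we have $|\Delta c_j(n)|\leq\eta_1\Phi_j(n)$ with $\eta_1=N^{O(1)}\eta$.

On any subinterval $[a,b]$ we have $\Phi_j\leq2\max(\Phi_j(a),\Phi_j(b))$. To see this, let the maximum of $\Phi_j$ on $[a,b]$ be $\Phi_j(n)=|c_i(n)|e^{R_i(n)-R_j(n)}$. If $R_i-R_j$ is non-increasing, summing $\Delta c_i$ from $a$ to $n$ gives $\Phi_j(n)\leq\Phi_j(a)+N\eta_1\Phi_j(n)$. Otherwise it is non-decreasing by \eqref{eq:R}, and we sum from $n$ to $b$.

Let $c_j$ be the value of $c_j(\cdot)$ at a point of $I$ where $\Phi_j$ is smallest. Then $|c_j(n)-c_j|\leq2N\eta_1\Phi_j(n)$ for all $n\in I$. Consequently
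\[\max_j|c_j|e^{R_j(n)}\geq\tfrac12\Phi(n),\qquad\Big|\ell_0w(n)-\sum_jc_jy_j(n)\Big|\leq N^{O(1)}\eta\,\Phi(n).\]
So every $n$ to be counted satisfies \eqref{eq:small} with exponent $\kappa-1$ and $J=\{j\mid c_j\neq0\}$.
\end{proof}

\begin{prop}\label{prop:window}
There is $\kappa'=\kappa'(d)$ such that every solution $f$ which is not eventually zero has $O((\log N)^{\kappa'})$ zeros in $[M,M+N]$, uniformly in $f$, $M\geq0$ and $N\geq2$.
\end{prop}
\begin{proof}
Let $\kappa$ be valid in Proposition \ref{prop:approx} for all orders up to $d$. We may assume that $N$ is large. That proposition gives $O((\log(M+N))^{\kappa+1})$ zeros in $[0,M+N]$. This suffices, with $\kappa'=(\kappa+1)^2$, unless $\log M>(\log N)^{\kappa+1}$. In the remaining case we compare $E$ with equations having constant coefficients.

Let $\mathcal O=\C[[u]]$. For each slope $\lambda$, the block of $\widetilde A$ with $\lambda_j=\lambda$ is $z^\lambda\widetilde A_\lambda$, where $\widetilde A_\lambda\in\Gl_{d_\lambda}(\mathcal O)$ reduces to $\diag(\rho_j)$ modulo $u$. Let $v$ be the corresponding part of the row $\ell_0T$, and let $\tau_\lambda(v)=\s(v)\widetilde A_\lambda$. As $\ell_0$ generates the module of $E$, the sum $\cL=\sum_k\mathcal O\tau_\lambda^kv$ is a lattice of rank $d_\lambda$.

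The map $\tau_\lambda$ induces a linear map on $\cL/u\cL$ with cyclic vector $v$. Its eigenvalues are among the $\rho_j$ with $\lambda_j=\lambda$, because $\prod_{\lambda_j=\lambda}(\tau_\lambda-\rho_j)$ raises the order in $u$ of every non-zero row. By Nakayama's lemma, $v,\tau_\lambda v,\ldots,\tau_\lambda^{d_\lambda-1}v$ is a basis of $\cL$. In this basis $\tau_\lambda$ is given by a companion matrix over $\mathcal O$. Its reduction $C_\lambda$ modulo $u$ is the companion matrix of an admissible equation with constant coefficients.

Change $T$ according to these bases, so that its first row consists of blocks $(1,0,\ldots,0)$, and truncate it at a sufficiently high fixed order. Applying the inverse of this matrix to $w(n)$ gives non-zero vectors $W(n)=(W_\lambda(n))_\lambda$ such that, for large $n$,
\[f(n)=\sum_\lambda\big(W_\lambda(n)\big)_1,\qquad W_\lambda(n+1)=n^\lambda\Big(C_\lambda W_\lambda(n)+O\big(n^{-1/s}|W(n)|\big)\Big).\]

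Put $\theta=M^{-1/4s}$. Call $\lambda$ \emph{significant} at $n\in[M,M+N]$ if $|W_\lambda(n)|\geq\theta|W(n)|$. If this holds and $\lambda'<\lambda$, then $|W_{\lambda'}(n+1)|\ll\theta^3|W_\lambda(n+1)|$, so $\lambda'$ is not significant at $n+1$. Hence, apart from fewer than $d$ points, $[M,M+N]$ splits into at most $d$ intervals, on each of which a single $\lambda$ is significant.

On such an interval, $\widetilde w(n)=W_\lambda(n)/\prod_{M\leq k<n}k^\lambda$ satisfies $|\widetilde w(n+1)-C_\lambda\widetilde w(n)|\leq\theta|\widetilde w(n)|$. Also $f(n)=0$ implies $|\widetilde w_1(n)|\leq d\theta|\widetilde w(n)|$. Translate the interval into $[100N,101N]$. Since $d\theta\leq e^{-(\log100N)^\kappa}$, Proposition \ref{prop:approx} for $C_\lambda$ finishes the proof.
\end{proof}

\section{Main results and dynamical Mordell-Lang}

We return to an arbitrary field and an arbitrary equation. Solutions are understood as in Section \ref{sec:prelim}.

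\begin{theo}\label{theo:main}
For every $d\geq1$ there is a constant $\kappa$ with the following property. Let $\Bbbk$ be a field of characteristic zero and $E$ a linear difference equation of order $d$ over $\Bbbk(z)$ with $h_0\neq0$. Then there are $l\geq1$ and $C>0$ such that, for every solution $f$ and every $a\in\{0,\ldots,l-1\}$, one of the following holds:
\begin{enumerate}
\item[(i)] $f(n)=0$ for all large $n\equiv a\pmod l$;
\item[(ii)] for all $M\geq0$ and $N\geq2$,
\[\#\{n\in[M,M+N]\mid n\equiv a\ (\mathrm{mod}\ l),\ f(n)=0\}\leq C(\log N)^\kappa.\]
\end{enumerate}
\end{theo}
\begin{proof}
Embed the field generated by the coefficients of the $h_i$ into $\C$. We first arrange that no transcendental element of $\Omega(E)$ has absolute value one. Let $\gamma_1,\ldots,\gamma_m$ be the transcendental elements. The embeddings of $\Q(\gamma_1,\ldots,\gamma_m)$ into $\C$ are the generic points of an irreducible variety over $\Q$, and they are dense in its set of complex points. Each $\gamma_i$ is non-constant on every geometric component, so the closed set $|\gamma_i|=1$ is nowhere dense. Thus some embedding avoids all these sets. It extends to an automorphism of $\C$. Applying this automorphism to $E$ applies it to the $\rho_j$, which gives what we want.

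For any solution $f$, the values $f(n)$ with $n\geq n_0$ lie in a finitely generated extension of the coefficient field. Our embedding extends to that field, so we may assume $\Bbbk=\C$.

Choose $l$ such that $\gamma^l=1$ for all roots of unity $\gamma\in\Omega(E)$. The vectors $w(ln+a)$ satisfy the system with matrix $A(lz+a+l-1)\cdots A(lz+a)$. Its types are $(l\lambda_j,\,l^{l\lambda_j}\rho_j^l)$. The submodule generated by $\ell_0$ is the module of a scalar equation $E_a$ of order at most $d$. The sequence $n\mapsto f(ln+a)$ satisfies $E_a$ from a point on that does not depend on $f$. We have $\Omega(E_a)\subset\{\gamma^l\mid\gamma\in\Omega(E)\}$, so $E_a$ is admissible. Now apply Proposition \ref{prop:window}.
\end{proof}

We have made no attempt to optimize $\kappa$. The theorem gives information on sparse sets of indices, about which density results say nothing.

\begin{cor}
Let $f$ be a solution of $E$ and let $P\in\Z[z]$ be non-constant with $P(\N)\subset\N$. Then $\{n\in\N\mid f(P(n))=0\}$ is the union of finitely many arithmetic progressions and a set with $O((\log N)^\kappa)$ elements below $N$. In particular, a solution that vanishes at all squares vanishes on an infinite arithmetic progression.
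\end{cor}
\begin{proof}
The class of $P(n)$ modulo $l$ depends only on that of $n$. Moreover $P$ is at most $(\deg P)$-to-one, and $P(n)\ll N^{\deg P}$ for $n\leq N$.
\end{proof}

\begin{defi}
A subset of $\N$ is \emph{thin} if there are $C,\kappa$ such that it has at most $C(\log N)^\kappa$ elements in every interval of length $N\geq2$.
\end{defi}

Finite unions and translates of thin sets are thin. Let $\seq_\Bbbk$ be the ring of sequences modulo finitely supported ones, and let $\overline{\seq}_\Bbbk$ be the ring of sequences modulo those with thin support. Both are $\Bbbk(z)$-$\s$-algebras.

We need the following facts from \cite[Section 2 and the proof of Theorem 3.1]{Wi}. Let $A\in\Gl_d(\Bbbk(z))$, and let $Y\in\Gl_d(\seq_\Bbbk)$ satisfy $\s(Y)=AY$. Then $R=\Bbbk(z)[Y_{ij},1/\det Y]$ is a Picard-Vessiot ring, and its total ring of fractions is a Picard-Vessiot extension. Every element of $R$ satisfies a linear difference equation over $\Bbbk(z)$. Finally, $R=\bigoplus_{a=0}^{l-1}e_aR$, where $l$ is the \emph{period} of $R$, $e_a$ is the indicator function of $a+\N l$, and each $e_aR$ is an integral domain.

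\begin{theo}\label{theo:PV}
Let $\Bbbk$ be a field of characteristic zero and $A\in\Gl_d(\Bbbk(z))$. Let $R$ and $l$ be as above.
\begin{enumerate}
\item[(i)] If $g\in R$ and $e_ag\neq0$, then the zeros of $g$ in $a+\N l$ form a thin set.
\item[(ii)] The ring $\overline{\seq}_\Bbbk$ contains a Picard-Vessiot extension of $\Bbbk(z)$ for $\s(y)=Ay$.
\item[(iii)] Let $X=\mathbb A^1\times\Gl_d$, and let $\phi\colon X\dashrightarrow X$ be given by $\phi(b,B)=(b+1,A(b)B)$. If the orbit of $x\in X(\Bbbk)$ is defined and $V\subset X$ is closed, then $\{n\in\N\mid\phi^n(x)\in V\}$ is the union of finitely many arithmetic progressions and a thin set.
\end{enumerate}
\end{theo}
\begin{proof}
Suppose (i) fails. By Theorem \ref{theo:main}, $g$ vanishes on a progression $a'+\N l'$ contained in $a+\N l$, where $l'$ is a positive multiple of $l$. Then $\prod_{0\leq k<l'/l}\s^{kl}(e_ag)=0$. But the factors are non-zero elements of the domain $e_aR$. This proves (i).

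By (i), a non-zero element of $R$ does not have thin support, so $R$ embeds into $\overline{\seq}_\Bbbk$. A non-zero divisor $g$ of $R$ has $e_ag\neq0$ for all $a$. Its zero set is therefore thin, and $g$ is invertible in $\overline{\seq}_\Bbbk$. So the total ring of fractions of $R$ embeds as well, which is (ii).

For (iii), let $x=(b,B)$. Then $\phi^n(x)=(b+n,Y(n))$, where $Y$ is a fundamental matrix of sequences for $A(z+b)$. For every regular function $g$ on $X$, the sequence $g(\phi^n(x))$ lies in the Picard-Vessiot ring generated by $Y$. Apply (i) to finitely many equations of $V$ and intersect the zero sets.
\end{proof}

Part (i) shows that the progressions can always be taken modulo the period of the Picard-Vessiot ring. In \cite[Proposition 3.5]{Wi} the corresponding statement, with a finite exceptional set, is conditional on Problem PV.

\section{The remaining conjecture}

A full solution of Problem SML would replace ``thin'' by ``finite'' in the results above. By \cite[Theorem 4.1]{Wi}, it would also replace $\overline{\seq}_\Bbbk$ by $\seq_\Bbbk$ in Theorem \ref{theo:PV}. We have not been able to prove this. Our argument only uses that $f(n)$ is very small at one complex place, and the following example shows that this information alone cannot give finiteness.

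\begin{ex}
Let $\gamma=(3+4\sqrt{-1})/5$. The equation $(\s-1)(\s-\gamma)y=0$ is admissible and has the solutions $f(n)=\gamma^n-c$. Each of them has at most one zero, and $\max(|f(n)|,|f(n+1)|)\geq|\gamma-1|/2$. Let $\varepsilon\colon\N\to\mathbb R_{>0}$ be any function. The powers of $\gamma$ are dense in the unit circle, so by Baire's theorem there is $c$ with $|f(n)|<\varepsilon(n)$ for infinitely many $n$. Thus the set counted in Proposition \ref{prop:approx} can be non-empty for arbitrarily large $N$, however small $\eta$ is chosen.
\end{ex}

\begin{thebibliography}{99}\small
\bibitem{Ba} A. Baker, \emph{Transcendental Number Theory}, Cambridge University Press, 1975.
\bibitem{BD} A. Barkatou, A. Duval, Sur les s\'eries formelles solutions d'\'equations aux diff\'erences polynomiales, Ann. Inst. Fourier 44 (1994), 495--524.
\bibitem{BBY} J. Bell, S. Burris, K. Yeats, On the set of zero coefficients of a function satisfying a linear differential equation, arXiv:1105.6078.
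\bibitem{BGT} J. Bell, D. Ghioca, T. Tucker, The dynamical Mordell-Lang problem, arXiv:1401.6659.
\bibitem{BeLu} Z. Benzaid, D. Lutz, Asymptotic representation of solutions of perturbed systems of linear difference equations, Stud. Appl. Math. 77 (1987).
\bibitem{Be} J.-P. B\'ezivin, Une g\'en\'eralisation du th\'eor\`eme de Skolem-Mahler-Lech, Quart. J. Math. 40 (1989).
\bibitem{BL} J.-P. B\'ezivin, V. Laohakosol, On the theorem of Skolem-Mahler-Lech, Exposition. Math. 9 (1991).
\bibitem{BN} G. Binyamini, D. Novikov, Wilkie's conjecture for restricted elementary functions, Ann. of Math. 186 (2017).
\bibitem{BP} E. Bombieri, J. Pila, The number of integral points on arcs and ovals, Duke Math. J. 59 (1989).
\bibitem{Ch} M. Chardin, Une majoration de la fonction de Hilbert et ses cons\'equences pour l'interpolation alg\'ebrique, Bull. Soc. Math. France 117 (1989).
\bibitem{De} Z. Deng, A proof of the common root conjecture for Legendre polynomials, arXiv:2609.22330.
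\bibitem{GX} D. Ghioca, J. Xie, The dynamical Mordell-Lang conjecture for skew-linear self-maps, with an appendix by M. Wibmer, arXiv:1803.03871.
\bibitem{KM} B. Kadets, D. Mangoubi, Root sharing and $2$-adic interpolation for Legendre polynomials, arXiv:2611.09312.
\bibitem{Le} B. Ya. Levin, \emph{Distribution of Zeros of Entire Functions}, American Mathematical Society, 1964.
\bibitem{MW} D. Mangoubi, A. Weller Weiser, On common roots of Legendre polynomials, preprint (cited from memory).
\bibitem{Me} C. Methfessel, On the zeros of recurrence sequences with non-constant coefficients, Arch. Math. 74 (2000).
\bibitem{NW} Yu. Nesterenko, M. Waldschmidt, On the approximation of the values of exponential function and logarithm by algebraic numbers, Mat. Zapiski 2 (1996), 23--42; arXiv:math/0002047.
\bibitem{PW} J. Pila, A. Wilkie, The rational points of a definable set, Duke Math. J. 133 (2006).
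\bibitem{Pr} C. Praagman, The formal classification of linear difference operators, Indag. Math. 45 (1983).
\bibitem{vdPS} M. van der Put, M. Singer, \emph{Galois Theory of Difference Equations}, Lecture Notes in Math. 1666, Springer, 1997.
\bibitem{Ru} L. Rubel, Some research problems about algebraic differential equations, Trans. Amer. Math. Soc. 280 (1983).
\bibitem{Tu} H. Turrittin, The formal theory of systems of irregular homogeneous linear difference and differential equations, Bol. Soc. Mat. Mexicana 5 (1960).
\bibitem{Wi} M. Wibmer, Skolem-Mahler-Lech type theorems and Picard-Vessiot theory, arXiv:1203.1449.
\end{thebibliography}
\end{document}
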